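\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\KK}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\p}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\kod}{\overline{\kappa}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ld}{ld}

\title{Vanishing cycles at infinity and rectification of affine planes in $\C^3$}
\author{Claude}
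\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $f$ be a complex polynomial in three variables whose zero fiber is an affine plane. The Abhyankar--Sathaye conjecture predicts that $f$ is a coordinate. In this article we prove it when the generic fiber of $f$ has negative logarithmic Kodaira dimension, with no condition on the degree of $f$, its Newton polyhedron or its singularities at infinity. Thus a plane in $\C^3$ is rectifiable if and only if its complement carries no logarithmic pluricanonical form, and if and only if its complement is $\A^1$-uniruled.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
Let $f$ be a polynomial in $n$ complex variables. It is a locally trivial fibration outside a finite set, its \emph{bifurcation set}, which may contain regular values because cycles can vanish at infinity. For $n=2$, H\`a and L\^e \cite{HL} detect this set by the Euler characteristic. For isolated singularities, Cassou-Nogu\`es and Raibaut \cite{CR} compute it by the Newton algorithm at infinity and identify it with the motivic bifurcation set. The basic theorem of this theory is due to Abhyankar--Moh \cite{AM} and Suzuki \cite{Su}: no cycle vanishes at infinity along a reduced fiber isomorphic to $\A^1$, and a polynomial with such a fiber is a \emph{coordinate}, that is, a component of an automorphism.

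The Abhyankar--Sathaye conjecture is the same assertion for a fiber isomorphic to $\A^{n-1}$. It is false for $n\geq 4$ by \cite{OA1,OA2}, so only $n=3$ is left. There it is known for equations of a special shape (Sathaye \cite{Sa}, Russell \cite{Ru}, Wright \cite{Wr}) and in low degree (Blanc--van Santen \cite{BvS}; see Kurz \cite{Ku} for quartics). The main general result is Kaliman's theorem \cite{Ka}: \emph{a polynomial on $\C^3$ whose general fibers are isomorphic to $\A^2$ is a coordinate.}

In this article we assume that one fiber is a plane, and we allow cycles to vanish at infinity along it. Our main result, Theorem \ref{main}, is the equivalence
$$f \text{ is a coordinate}\iff \kod(\text{generic fiber})=-\infty\iff \kod\big(\C^3\setminus f^{-1}(0)\big)=-\infty ,$$
where $\kod$ is the logarithmic Kodaira dimension. In particular a plane is rectifiable as soon as its complement is $\A^1$-uniruled (Corollary \ref{uniruled}). We also obtain a criterion which only involves the Newton polyhedron of $f$ and needs no non degeneracy (Corollary \ref{newton}). We do not prove the whole conjecture: the case $\kod\geq 0$ remains open.

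More precisely, a smooth complex affine surface with $\kod=-\infty$ is ruled by affine lines, but in a family the ruling need not be defined over the function field of the base, as Dubouloz and Kishimoto showed in \cite{DK}. If it is, we reduce to Kaliman's theorem (Proposition \ref{cylinder}). If it is not, the generic fiber is a twisted Milnor fiber of a du Val singularity (Proposition \ref{duval}). This is the main case. It cannot be excluded by topology, since it occurs on the Russell cubic (Example \ref{russell}). In Theorem \ref{structure} we show that the family is then isotrivial over $\C^*$, with at most one exceptional fiber. The proof combines a locally nilpotent derivation with a cohomological argument at infinity and Kawamata--Viehweg vanishing.

Finally, we locate the plane with respect to this trivialization by a non archimedean argument (Proposition \ref{position}). We conclude by degenerating derivations, as Makar-Limanov \cite{ML} and Derksen \cite{De} did for the Russell cubic.

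\section{The generic fiber}

\begin{notation}
Let $A=\C[x_1,x_2,x_3]$ and let $f\in A$ be such that $A/(f)$ is a polynomial ring in two variables. We write $t=f$, $K=\C(t)$ and $R=A\otimes_{\C[t]}K$. We denote by $F_a$ the fiber $f^{-1}(a)$ and by $F$ a very general fiber. We put $\Omega=dx_1\wedge dx_2\wedge dx_3$ and $\omega=\Omega/dt$. A \emph{line} is a curve isomorphic to $\A^1$. A \emph{cylinder} in $\Spec R$ is an open subset which is, over $K$, the product of $\A^1$ and a curve.
\end{notation}

\subsection{Vanishing cycles}

\begin{prop}[All cycles vanish at $0$]\label{cycles}
For $a\neq 0$ the specialization $H^*_c(F_a,\Z)\to H^*_c(F,\Z)$ is an isomorphism. If $T$ is the monodromy around $0$, then $T-1$ is invertible on $H^2_c(F,\Z)$ and on $H^3_c(F,\Z)$. Every $f-a$ is irreducible.
\end{prop}
\begin{proof}
We use the usual decomposition into vanishing cycles (compare \cite{Br}). As $f$ is irreducible, it is not composite, so $F$ is irreducible. Let $V_a$ be the cone of the specialization at $a$. Cut $\C$ into an open half-plane without bifurcation value and a closed half-plane. The compactly supported cohomology of the preimage of the second one is $\bigoplus_a V_a[-1]$. Hence $\bigoplus_a H^i(V_a)$ is isomorphic to $H^i_c(F)$ for $i\leq 3$ and vanishes otherwise. The same description holds for $H^i(V_0)$ alone, since $F_0$ is a reduced plane. These groups are finitely generated, so $V_a=0$ for $a\neq 0$. In particular $F_a$ is irreducible, and it is reduced since $f$ is not composite. The sheaves $R^if_!\Z$ are locally constant on $\C^*$, and $\C^3\setminus F_0$ has the homology of a circle. The assertion on $T$ follows from the Wang sequence.
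\end{proof}

Thus $R$ is factorial and $R^\times=K^\times$. If $\nu_a$ denotes the order along $F_a$, then $A=\{g\in R\mid \nu_a(g)\geq 0 \text{ for all } a\in\C\}$.

\subsection{Locally nilpotent derivations}\label{lnd}
We use the following standard facts, see \cite{Fr}. The kernel of a locally nilpotent derivation of a domain contains the units, and contains the factors of each of its non zero elements. If the derivation is non zero, inverting these elements gives a polynomial ring in one variable. Let $\gr A$ be the graded ring of a discrete valuation. The part of top degree of a non zero locally nilpotent derivation $\partial$ of $A$ is a non zero homogeneous locally nilpotent derivation $\bar\partial$ of $\gr A$. It kills the leading form $\bar g$ of every $g$ in $\ker\partial$.

\begin{prop}[The cylindrical case]\label{cylinder}
If $\Spec R$ contains a cylinder, then $f$ is a coordinate.
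\end{prop}
\begin{proof}
As $R$ is factorial, we can assume that the cylinder is a principal open subset. Clearing denominators gives a non zero locally nilpotent derivation of $A$ which kills $f$. Its kernel is a polynomial ring $\C[g,h]$ by Miyanishi \cite{Mi1}, and $(g,h):\A^3\to\A^2$ is surjective by Bonnet \cite{Bo}. So the curve $f=0$ of this plane is smooth and dominated by $\A^2$, hence is a line. By \cite{AM,Su} we can assume $f=g$.

Then $h:F\to\A^1$ is an $\A^1$-fibration, and its fibers are disjoint unions of lines \cite{Mi2}. Let $\Sigma$ be the set of its reducible or non reduced fibers and $\Sigma'$ the set of their components. There is an equivariant exact sequence
$$0\to H^2_c(F)\to\Z^{\Sigma'}\to\Z^{\Sigma}\to H^3_c(F)\to 0,$$
in which a component of multiplicity $m$ is sent to $m$ times its fiber. By Proposition \ref{cycles}, the middle map is bijective on the coinvariants and on the invariants of $T$. The first fact shows that above each orbit of $\Sigma$ there is a single orbit of $\Sigma'$, with $m=1$. The second one then shows that each fiber has one component. So $\Sigma$ is empty, $F\simeq\A^2$, and Kaliman's theorem applies.
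\end{proof}

\subsection{Generic fibers without cylinder}
From now on, and until the proof of Theorem \ref{main} is complete, we assume
\begin{equation}\label{hyp}
\kod(F)=-\infty \quad\text{and}\quad \Spec R \text{ contains no cylinder.}
\end{equation}
In particular $R$ has no non zero locally nilpotent $K$-derivation.

\begin{prop}[Twisted Milnor fibers]\label{duval}
We have $\Spec R=S\setminus C$, where $S$ is a normal projective surface over $K$ and $C$ is an ample smooth rational curve. Let $\deg$ be the pole order along $C$. Then $\gr R\otimes\bar K=\bar K[p,q]^\Gamma$, with the usual grading up to a factor, where $\Gamma\subset SL_2$ is finite and
\begin{itemize}
\item either $\Gamma$ is not abelian (types $D$ and $E$),
\item or $\Gamma$ is cyclic of order $N\geq 3$ and the Galois group exchanges its two axes (type $A$).
\end{itemize}
The ring $\gr R$ has no non zero homogeneous locally nilpotent $K$-derivation.
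\end{prop}
\begin{proof}
Run the log minimal model program over $K$ on a normal crossings completion of $\Spec R$, see \cite{KM}. As $\Spec R$ is affine, each contracted curve meets the boundary and the boundary does not disappear. We reach a dlt Mori fiber space $(S,D)$ with $S\setminus D$ open in $\Spec R$. If its base is a curve, the general fiber meets $D$ once and we get a cylinder. So $D$ and $-(K_S+D)$ are ample. By adjunction, $D$ is geometrically a smooth rational curve through at most three singular points of $S$, or the union of two such curves with one node, each through at most one singular point.

A boundary component of square $0$ on which $K_S+D$ is negative supports a fiber of a pencil whose general member meets the boundary once. This gives a cylinder when the pencil is defined over $K$. A toric weighted blow-up at a $K$-point produces such a component in three cases: $D$ has two components defined over $K$ (use the node); $D$ is geometrically irreducible with at most one singular point of $S$ (use any smooth $K$-point); it has exactly two, both defined over $K$ (use one of them). If $D$ has two conjugate components, blow up the node. They become disjoint with the same square, which is $\leq 0$ by the Hodge index theorem and $\neq 0$ by \eqref{hyp}. We contract them.

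Hence we can assume that $D=C$ is geometrically irreducible and passes through three singular points or two conjugate ones. A curve of $\Spec R$ outside $S\setminus C$ would be principal and give a non constant unit on $S\setminus C$. So $\Spec R=S\setminus C$, and $\operatorname{div}\omega=-(r+1)C$ with $r\geq 1$. By Kawamata--Viehweg vanishing, $\gr R$ is the section ring of the $\Q$-divisor $C|_C$. This cone is Gorenstein and log terminal, hence du Val, and its isotropy along $C$ gives the two cases.

A homogeneous locally nilpotent derivation of $\gr R$ lifts to one of $\bar K[p,q]$, whose kernel is generated by a linear form. This form defines a point of $\mathbb P^1$ fixed by $\Gamma$ and by the Galois action. There is no such point.
\end{proof}

So $F$ is a smooth surface defined by a du Val equation plus terms of lower degree. The group $H^2_c(F,\Z)$ is the corresponding root lattice $Q$, of rank $n$, the Picard group of $F$ is $Q^\vee$, and
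\begin{equation}\label{euler}
H^3_c(F_a,\Z)=0,\qquad \chi(F_a)=n+1 \qquad (a\neq 0).
\end{equation}

\begin{lem}[Normal form in type $A$]\label{normal}
In type $A$, the integer $N$ is odd. With $\tau^2=t$, there are $w\in R$ of degree $2$ and conjugate elements $u,v\in R[\tau]$ of degree $N$ which generate $R[\tau]$ over $\C(\tau)$ and satisfy
$$uv=c(t)\prod_{i=1}^N(w-\rho_i),\qquad \sum_i\rho_i=0,\qquad \Omega=d\tau\wedge\frac{du}{u}\wedge dw .$$
The algebraic functions $\rho_i$ are unramified over $\C^*$ and permuted cyclically around $0$.
\end{lem}
\begin{proof}
Such an equation exists over the quadratic extension $K'$ which separates the axes. A local monodromy acts on $Q$ by $\pm\pi$, where $\pi$ is the permutation of the $\rho_i$, and the sign is $-$ exactly when $K'$ ramifies. Since $N\geq 3$, no permutation acts as $-1$. So nothing ramifies over $\C^*$, $K'=\C(\tau)$ and $T=-\pi$. The determinant of $1+\pi$ on $Q$ is $\frac12\prod(1-(-1)^\ell)$, where $\ell$ runs over the lengths of the cycles of $\pi$. It is $\pm1$ only for a single cycle of odd length. The conjugation changes the sign of $du/u\wedge dw$, so the formula for $\Omega$ is obtained by multiplying $w$ by an element of $K^\times$.
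\end{proof}

\begin{example}[The Russell cubic]\label{russell}
The threefold $x+tx^2+z^2+w^3=0$ is diffeomorphic to $\C^3$ but not isomorphic to it \cite{ML}. The fiber $t=0$ is a plane and the other fibers of $t$ are Milnor fibers of type $A_2$. So the rest of the proof has to use the algebraic structure of $\A^3$.
\end{example}

\section{The fibers over the non zero values}

\begin{thm}[Structure over $\C^*$]\label{structure}
Assume \eqref{hyp}. There are a smooth complex surface $\Phi$, defined by a du Val equation plus lower terms, and a cyclic group $G$ of automorphisms of $(\Phi,\deg)$ such that
$$R=\big(\cO(\Phi)\otimes\C(\theta)\big)^G,\qquad \theta^{|G|}=t .$$
For all $a\neq 0$, with at most one exception, $\nu_a$ is the Gauss valuation, that is, it is trivial on $\cO(\Phi)$. In type $A$, $\Phi$ is the surface $\xi^2-\eta^2=1-\zeta^N$, and $G$ is generated by $\eta\mapsto-\eta$ and $\zeta\mapsto e^{2i\pi/N}\zeta$.

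An exception can only occur in type $A$ with $N=3$. Rescale $f$ so that it is $a=1$, and take the branch $\tau(1)=1$. Then there is a valuation $\ord$ on $\gr R$, extended to this branch, with
$$\ord(t-1)=2,\qquad \ord(\bar\xi+\bar\eta)=\ord\bar\zeta=-1,\qquad \ord(\bar\xi-\bar\eta)=-2,$$
such that each homogeneous element of order $\geq 0$ is the leading form of an element of $R$ regular along $F_1$.
\end{thm}
\begin{proof}
Types $D$ and $E$ are treated in subsection \ref{DE}. In type $A$ we attach to each $a\neq 0$ a single valuation of $\gr R$ (Lemma \ref{unique}), we compute it (Lemma \ref{ineq}), we show that it determines $\gr A$ near $a$ (Lemma \ref{lift}), and we conclude in subsection \ref{endA}.
\end{proof}

\subsection{Types $D$ and $E$}\label{DE}
Fix $a\neq 0$. Let $O=\C\{\eps\}$ be a finite extension of $\C\{t-a\}$, which we enlarge when needed. Write the generic fiber in versal form, and scale its weighted coordinates so that the parameters lie in $O$ but not all in $\eps O$. We call this model the \emph{core}. Its special fiber has only du Val points of Milnor number $<n$. If one of the coordinates has a pole along $F_a$, scale them by the least weighted factor which removes the poles; the special fiber then becomes the du Val cone. In both cases we get a model $\mathcal Z$, with special fiber $Z$, and a morphism $\Spec(A\otimes O)\to\mathcal Z$ which is an isomorphism on generic fibers. It does not contract $F_a$ to the vertex of the cone.

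\begin{lem}
The map $F_a\to Z$ is dominant.
\end{lem}
\begin{proof}
By Proposition \ref{cycles}, for $t$ close to $a$ the group $H_2(F_t)$ is generated by cycles contained in a fixed compact subset of $\C^3$. If $F_a$ is contracted to a point, these cycles lie in a Milnor fiber of rank $<n$, which is absurd.

Assume that the image is a curve, and choose a function $\varphi$ on $\mathcal Z$ which is not constant on it. Localizing $O[\varphi]$ at $(\eps)$, we get a birational morphism from a normal affine surface, which contracts $F_a$ to a regular point and is an isomorphism elsewhere. So $F_a$ becomes an open part of one component of a tree of exceptional curves. A missing point or branch which does not lead to $Z$ would be a contractible connected component of the boundary of an affine surface, which is impossible. Hence a desingularization $\tilde F$ of $F_a$ has an $\A^1$-fibration over an affine curve.

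Complete $\tilde F$ to a ruled surface $\bar F$. The boundary contains a whole fiber $\phi$ and a section. The lattice $\phi^\perp/\phi$ in $H^2(\bar F,\Z)$ is a standard lattice $\Z^k$, up to sign. So $H^2_c(F_a)\to H^2(\bar F)$ embeds $Q$ isometrically in $\Z^k$. This embedding is primitive. Indeed, the monodromy at $a$ is trivial, so each element of $Q^\vee$ is the class of a line bundle on the regular scheme $\Spec(A\otimes\C\{t-a\})$. Restrict it to $\tilde F$, extend it to $\bar F$ and correct it by a multiple of the section: the corresponding linear form on $Q$ extends to $\Z^k$.

But $Q$ contains $D_4$ primitively, and $D_4$ has no primitive embedding in $\Z^k$. Indeed, if the central root is $e_1-e_2$, each of the three others involves exactly one of $e_1,e_2$. Two of them are then, up to symmetry, $-e_1\pm e_3$, and their sum is divisible by $2$.
\end{proof}

The two normal models define the same valuation, so they coincide and $F_a\simeq Z$. By \eqref{euler}, $Z$ is smooth and $\mathcal Z$ is the core.

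The periods of the standard $2$-form on the roots identify the base of the versal family with the quotient of $Q^\vee\otimes\C$ by the Weyl group, and the discriminant with the image of the root hyperplanes \cite{Lo}. On the core, $\omega$ differs from this form by a unit of $O$. So the periods of $\omega$ on the roots are algebraic functions of $t$ without zero, pole or ramification over $\C^*$, that is, monomials. They have the same exponent, since they are additive and the Dynkin diagram is connected. Hence $R\otimes\bar K\simeq\cO(\Phi)\otimes\bar K$ for a constant surface $\Phi$, and every $\nu_a$ with $a\neq0$ is the Gauss valuation.

The linear algebraic group of automorphisms of $(\Phi,\deg)$ is finite. Indeed, a subgroup $\mathbb G_a$ would give a locally nilpotent derivation of the cone, and a subgroup $\mathbb G_m$ would fix pointwise the curve at infinity, which has three marked points, and make $\Phi$ a cone. Let $G$ be the image of the Galois group of $K$ in it. For $a\neq 0$, the residue field of $\nu_a$ is all of $\C(\Phi)$, so the inertia at $a$ acts trivially. Thus $G$ is cyclic, and Theorem \ref{structure} follows in these types.

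\subsection{Type $A$: the leading derivation}
\begin{notation}
We use Lemma \ref{normal}. After a linear change of coordinates, $f$ is monic in $x_3$. Let $\bar\partial$ be the derivation of $\gr A\subset\gr R$ induced by $\partial/\partial x_3$. By Proposition \ref{duval}, $\bar\partial t\neq 0$. Inverting the non zero homogeneous elements of $\ker\bar\partial$ turns $\gr A$ into $\KK[s]$, where $\KK$ is a graded field and $s$ is homogeneous. Let $d\geq 1$ be the degree of $t$ in $s$. A non zero homogeneous prime $\p$ of $\KK[s]$ \emph{lies over $a$} if it contains $t-a$.
\end{notation}

\begin{lem}[Uniqueness]\label{unique}
For $a\neq 0$, exactly one prime $\p_a$ lies over $a$.
\end{lem}
\begin{proof}
\emph{A compactification.} The restriction of $-\deg$ to $\C(x_1,x_2)$ is a divisorial valuation. Let $E$ be its divisor on a smooth projective completion $P$ of $\A^2$. The kernel of $\bar\partial$ is algebraic over $\gr\C[x_1,x_2]$, and $t$ is transcendental over it. Let $\X$ be the normalization of $P\times\A^1_t$ in $\C(x_1,x_2,x_3)$. As $f$ is monic, $\A^3$ is the preimage of $\A^2\times\A^1$, and the fiber $\X_a$ is irreducible. The valuation $-\deg$ is given by a boundary divisor $Y$ of $\X$, finite over $E\times\A^1$.

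Localize $\X$ at the generic point of $E$, and remove the boundary components other than $Y$. We obtain the complement of a divisor in a normal affine surface, which is affine by a theorem of Nagata \cite{Na}. Its ring consists of the elements of degree $\leq 0$ of $\C(x_1,x_2)[x_3]$. So the trace of $Y$ on it is the spectrum of the degree zero part $\KK[s]_0$. This ring is normal and finite over $\C(E)[t]$, so no point of $Y$ has been removed. We conclude that the primes over $a$ correspond bijectively to the components of $Y_a$, that $Y$ is normal at their generic points, and that they lie in no other boundary divisor.

\emph{A cohomology class.} Let $e_0$ be a component of $Y_a$, and work over a small disc around $a$, so that $\X$ retracts on $\X_a$. By \eqref{euler}, the restriction $H^2(\X_a,\Q)\to H^2(\X_a\setminus F_a,\Q)$ is onto. So there is a class $c\in H^2(\X,\Q)$ with positive degree on $e_0$ and degree $0$ on the other curves of $\X_a\setminus F_a$. On a nearby fiber, $c$ has positive degree on $Y_t$ and degree $0$ on the other boundary curves.

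Let $\tilde\X\to\X$ be a log resolution, isomorphic over $\A^3$, whose generic fiber dominates $S$. After scaling $c$, its restriction to $\tilde\X_t$ differs from the pull-back of $C$ by a class coming from $H^2_c(F_t)=H^2_c(F_a)$. We correct $c$ by this compactly supported class. As $H^1(\tilde\X_t)=0$, a class of $H^2(\tilde\X,\Q)$ which vanishes on $\tilde\X_t$ is a combination of the components of $\tilde\X_a$. Therefore $c$ is represented on $\tilde\X$ by a $\Q$-divisor $L$ supported outside $\A^3$, whose horizontal part is the closure of the pull-back of $C$.

The vertical part of $L$ is exceptional over $\X$, and $L$ is numerically trivial over $\X$. By the negativity lemma \cite[3.39]{KM}, these conditions determine $L$. Since $L$ determines $e_0$, the curve $Y_a$ is irreducible.
\end{proof}

For a divisorial valuation $\mu$ and a rational form $\alpha$ of top degree, let $\ld_\mu(\alpha)$ be the log discrepancy, which is $1+\ord_\mu\alpha$ when $\mu$ is normalized. Let $\bar\Omega=d\tau\wedge d\bar u/\bar u\wedge d\bar w$ be the leading form of $\Omega$. The form
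\begin{equation}\label{toric}
\Lambda_a=\frac{dt}{t-a}\wedge\frac{d\bar u}{\bar u}\wedge\frac{d\bar w}{\bar w}=\frac{2\tau\,\bar\Omega}{(t-a)\bar w}
\end{equation}
has non negative log discrepancy at every valuation.

\begin{lem}[A degree inequality]\label{ineq}
Let $k_a=\ord_{\p_a}(t-a)$ and $l_a=-\ord_{\p_a}\bar w$. Then $(k_a,l_a)=(1,0)$ for all $a\neq 0$, except for at most one value, where $(k_a,l_a)=(2,1)$.
\end{lem}
\begin{proof}
As $\partial/\partial x_3$ preserves $\Omega$, the derivation $\bar\partial$ preserves $\bar\Omega$. So $\bar\Omega$ is the product of $ds$ by a form on the fraction field of $\KK$. Its log discrepancy is $1$ at each prime $\p$ and $-1$ at $s=\infty$. Then \eqref{toric} gives
$$l_a\geq k_a-1,\qquad \ord_\p\bar w\leq 1-\tfrac12\ord_\p t<1\ \text{ for } \p \text{ over } 0,\qquad \deg_s\bar w\geq 1-d/2 .$$
A prime which lies over no value is a prime divisor of $\gr R$. If it contains $\bar w$, then $\bar w$ has order $1$ there, and it contains all homogeneous elements of degree not divisible by $N$. So the degrees of $\KK$ are divisible by $N$, that of $s$ is not, and the prime is $(s)$. Hence these primes contribute at most $1$ to $\deg_s\bar w$. By Lemma \ref{unique}, $\p_a$ has degree $d/k_a$ in $s$. Counting the zeros and poles of $\bar w$, we get
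$$\sum_{a\neq 0}\frac{l_a}{k_a}\leq\frac{1-\deg_s\bar w}{d}\leq\frac12 .$$
Together with $l_a\geq k_a-1$, this proves the lemma.
\end{proof}

\begin{lem}[Lifting of leading forms]\label{lift}
Let $a\neq 0$. A homogeneous element $h$ of $\gr R$ is the leading form of an element of $R$ regular along $F_a$ if and only if $\ord_{\p_a}h\geq 0$.
\end{lem}
\begin{proof}
The condition is clearly necessary. For the converse we keep the notation of the proof of Lemma \ref{unique} and work over the local ring of $a$. The divisor $L$ is effective by the negativity lemma, and it has non negative degree on the boundary curves of the fibers. So it is nef and big. Let $\tilde Y$ be the strict transform of $Y$ and $m=\deg h$. By Kawamata--Viehweg vanishing, the residue map
$$H^0\big(K_{\tilde\X}+\tilde Y+\lceil(m+r)L\rceil\big)\to H^0\big(K_{\tilde Y}+\lceil(m+r)L\rceil|_{\tilde Y}\big)$$
is onto. A section on the left is $g\Omega$, with $g\in R$ regular along $F_a$ and $\deg g\leq m$. Each curve $e$ of $\tilde Y$ defines a valuation $\mu_e$ of $\gr R$, by viewing elements of degree $j$ as rational sections of $jL|_{\tilde Y}$. The form $h\bar\Omega$ gives a section on the right if $\mu_e(h)+\ld_{\mu_e}(\bar\Omega)>0$ for all $e$.

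If $e$ is horizontal, $\mu_e$ is given by a divisor of the cone and this is clear. Above the generic point of $e_0$, the divisor $L$ is a multiple of the pull-back of $E$, so $\mu_{e_0}$ is proportional to $\ord_{\p_a}$. The other vertical curves $e$ are contracted in $\X$. They are orthogonal to $L$ and their intersection form is negative definite. Hence $\ord_{\p_a}\geq 0$ implies $\mu_e\geq 0$ on homogeneous elements of $\gr R$. This applies to $h$ and, by Lemma \ref{ineq}, to $(t-a)\bar w^2$. By \eqref{toric}, $\ld_{\mu_e}(\bar\Omega)\geq\mu_e((t-a)\bar w)>0$.
\end{proof}

\subsection{Type $A$: end of the proof of Theorem \ref{structure}}\label{endA}
Fix $a\neq 0$, put $\eps=t-a$, and extend scalars to $O=\C[[\eps]]$, choosing a branch of $\tau$. We rescale $u$ and $v$ so that $uv=p(w):=\prod(w-\rho_i)$. ``Regular'' means regular along $F_a$. The bracket $\{g,h\}=dg\wedge dh/\omega$ is a Jacobian determinant with $f$, so it preserves regularity. Up to units of $O$ we have $\{u,w\}=u$ and $\{v,w\}=v$.

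\begin{lem}\label{gauss}
If $\nu_a(u)=0$ and $w+c$ is regular for some $c\in O[\eps^{-1}]$, then $A\otimes O=O[u,v,w]$, and the $\rho_i$ lie in $O$ and are distinct modulo $\eps$.
\end{lem}
\begin{proof}
The bracket of $u$ and $W=w+c$ does not vanish on $F_a$, so their restrictions are algebraically independent. Hence $A\otimes O=O[u,\eps^jv,W]$, where $q(W)=\eps^jp(W-c)$ is primitive, and $F_a$ has equation $uv'=q(W) \bmod \eps$. Its Euler characteristic is the number of distinct roots of $q \bmod\eps$, and equals $N$ by \eqref{euler}. As $\sum\rho_i=0$, the lemma follows.
\end{proof}

\emph{Case $(k_a,l_a)=(1,0)$.} Rescale $u,v$ so that $\bar u,\bar v$ have order $0$ at $\p_a$. By Lemma \ref{lift}, there are regular elements $w+c$ and $u+\alpha(w)$. Their bracket shows that $u$ is regular, and $u/\eps$ is not, by Lemma \ref{lift}. So Lemma \ref{gauss} applies.

\emph{Case $(k_a,l_a)=(2,1)$.} By Lemma \ref{lift}, some $W=\eps w+c$ is regular and no $w+c'$ is. So $W$ is not constant on $F_a$, and a monic polynomial of degree $j$ in $w$ has $\nu_a\leq-j$. But $\eps\bar w^2$ has a regular lift, which for $N\geq 5$ would be a polynomial in $w$. Hence $N=3$.

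After rescaling and possibly exchanging $u,v$, the orders of $\bar u,\bar v$ are $0,-3$. So there are regular elements $u+\alpha w+\alpha'$ and $\eps^2v+\beta w+\beta'$. Their brackets with $W$ show that $\eps u$ and $\eps^3v$ are regular, and it follows that $\alpha,\beta\in O$. As $\nu_a(uv)\leq-3$, one of $\eps u$, $\eps^3v$ has $\nu_a=0$. Call it $U$. Then $U/\eps+\gamma w+\gamma'$ is regular for some $\gamma\in O$.

If $\gamma\in\eps O$, some $U/\eps+\gamma''$ is regular. Its bracket with $W$ is $U$, which is a non zero constant on $F_a$. Then these two elements generate $(A\otimes O)[1/U]$ over $O[1/U]$, so $F_a\simeq\A^2$, contrary to \eqref{euler}. So $\gamma$ is a unit. The substitution $w\mapsto w+U/(\gamma\eps)$ extends to an automorphism of the generic fiber which fixes $U$ and $\omega$, and Lemma \ref{gauss} applies in the new coordinates.

\emph{Conclusion.} In both cases the differences $\rho_i-\rho_j$ have no zero or pole at $a$. They are therefore monomials, with a common exponent by additivity. By Lemma \ref{normal}, $p(w)=w^N-\lambda t^{j}$ with $\lambda\in\C^*$ and $j$ prime to $N$. Multiplying $u$ by an element of $\C(\tau)$, and $v$ by its conjugate, we shift the orders of $\bar u$ and $\bar v$ at the primes $\p_a$ by arbitrary multiples of $k_a$, independently. So we can make them $(0,0)$ at every non exceptional value. After a possible exchange of $u$ and $v$, we can also make them $(-1,-2)$ at the exceptional one. Then $c(t)$ is a monomial. Multiplying $u$ by a monomial in $\tau$, we reach $uv=1-\zeta^N$, where $\zeta$ is a constant multiple of $t^{-j/N}w$. We put $u=\xi+\eta$ and $v=\xi-\eta$. Theorem \ref{structure} now follows from Lemmas \ref{lift} and \ref{gauss}. \qed

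\section{Planes and logarithmic Kodaira dimension}

\subsection{The rectification theorem}

\begin{thm}\label{main}
Let $f$ be a polynomial in $\C[x_1,x_2,x_3]$ whose scheme-theoretic zero fiber $F_0$ is isomorphic to $\A^2$. The following conditions are equivalent:
\begin{enumerate}
\item $f$ is a coordinate;
\item $\kod(\A^3\setminus F_0)=-\infty$;
\item the generic fiber of $f$ has logarithmic Kodaira dimension $-\infty$.
\end{enumerate}
\end{thm}
\begin{proof}
Clearly (1) implies (2). By Fujino \cite{Fu}, for a dominant morphism from an affine variety, $\kod$ of the source is at least the sum of those of the base and of a very general fiber. As $\kod(\C^*)=0$, (2) implies (3).

Assume (3). By Proposition \ref{cylinder} it is enough to show that \eqref{hyp} is impossible. Under this assumption Theorem \ref{structure} describes $A$ over $\C^*$. In Proposition \ref{position} we show that $F_0$ lies over a single point of $\Phi$. In subsection \ref{end} we deduce that $A$ contains many functions bounded at $t=\infty$, which contradicts Lemma \ref{degenerate}.
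\end{proof}

\begin{cor}\label{uniruled}
A plane in $\C^3$ is rectifiable if and only if its complement is $\A^1$-uniruled, that is, dominated by the product of $\A^1$ and a surface.
\end{cor}
\begin{proof}
An $\A^1$-uniruled variety has $\kod=-\infty$.
\end{proof}

\begin{cor}[A Newton polyhedron criterion]\label{newton}
If $F_0\simeq\A^2$ and $f$ has weighted degree at most $w_1+w_2+w_3$ for some positive integral weights $w_i$, then $f$ is a coordinate.
\end{cor}
\begin{proof}
A logarithmic $m$-canonical form on $\A^3\setminus F_0$ is $g\cdot(\Omega/f)^m$ with $g$ a polynomial. The monomial valuation with weights $-w_i$ forces $g$ to be constant. If $g\neq0$, then $\Omega/f$ is a logarithmic form, so it has a non zero class in $H^3(\A^3\setminus F_0,\C)=0$.
\end{proof}

\subsection{Complement of the proof of Theorem \ref{main}}
We assume \eqref{hyp} and use the notation of Theorem \ref{structure}. Let $\delta$ be the degree in $t$ on $\cO(\Phi)\otimes\C(\theta)$. An element with $\delta\leq 0$ has a \emph{value at infinity} in $\cO(\Phi)$.

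\subsubsection{Two degenerations}
The first point below is Derksen's argument \cite{De}.

\begin{lem}\label{degenerate}
\begin{enumerate}
\item The ring $\cO(\Phi)$ is not finite over the ring of values at infinity of elements of $A$.
\item No element of $A$ has an expansion in $\cO(\Phi)(\!(\theta)\!)$ which begins with $t^{-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\gr A$ be the graded ring for $\delta$ in case (1), and for the order in $\theta$ in case (2). In both cases $\gr A\otimes_{\C[t]}K\simeq R$. So by \eqref{hyp}, no non zero locally nilpotent derivation of $\gr A$ kills $t$.

If (2) fails, $t$ is a unit of $\gr A$, and it is killed by the derivation induced by $\partial/\partial x_3$.

Suppose that (1) fails. As $\delta(f)>0$, we can assume $\delta(x_1)>0$. A power of $\bar x_1$ is $t^jh$, with $j\geq1$ and $h\in\cO(\Phi)$. An integral equation for $h$ over the degree zero part of $\gr A$ shows that $t$ divides a power of $\bar x_1$ in $\gr A$. The derivation induced by $\partial/\partial x_3$ kills $\bar x_1$, so it kills $t$ by subsection \ref{lnd}.
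\end{proof}

\subsubsection{Lines on $\Phi$}

\begin{lem}\label{nolines}
The surface $\Phi$ contains no non empty $G$-stable finite union of disjoint lines.
\end{lem}
\begin{proof}
We claim that $\Phi$ has an equation $y^e=P(x,z)$, with $e\in\{2,3\}$, such that $G$ contains the reflection $\iota:y\mapsto e^{2i\pi/e}y$, and such that one of the following holds:
\begin{enumerate}
\item[(a)] the weighted leading form of $P$ is $x^p+z^q$, with $p,q\geq 2$ coprime;
\item[(b)] this form is $x^2+z^4$ or a reduced binary cubic, and a generator $g$ of $G$ moves each of its zeros at infinity.
\end{enumerate}
In type $A$ we have (a) with $y=\eta$. Otherwise we use that $g$ induces $T$, and that $T-1$ is invertible on $Q$ and $Q^\vee/Q$. So $|G|$ is not a prime power. Types $E_7$ and $D_n$ with $n>4$ do not occur, since there every isometry fixes a non zero element of $Q^\vee/Q$. The group $G$ acts faithfully on the cone. Call an element \emph{radial} if it acts through the grading, or equivalently, trivially on the curve at infinity. Radial elements act trivially on $Q^\vee/Q$, and their order divides the weight of each non zero versal parameter of $\Phi$.
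\begin{itemize}
\item For $E_8$ the coordinates have weights $(15,10,6)$ and all elements are radial. The weights of the parameters are $2,8,12,14,18,20,24,30$. So $G$ contains an element of order $2$ or $3$, which gives (a).
\item For $E_6$ the weights are $(6,4,3)$, and those of the parameters are $2,5,6,8,9,12$. The element $g$ is not radial, so it exchanges the two marked points of index $3$. The odd part of $G$ is radial and non trivial. It has no element of order $5$, since the parameter of weight $5$ alone defines a singular surface. So it has an element of order $3$, which gives (b).
\item For $D_4$ the weights are $(3,2,2)$, and $g$ permutes cyclically the three marked points. The order of the radial element $g^3$ divides $4$ or $6$ and is not a power of $3$. So $G$ contains the radial involution, which gives (b).
\end{itemize}

Let $\ell$ be a line of a stable disjoint union. If $\iota\ell\neq\ell$, then $\ell$ misses the fixed curve $y=0$, so $y$ is constant on $\ell$. If $\iota\ell=\ell$, then either $y=0$ on $\ell$, or $\ell$ meets $y=0$ once and transversally. In all cases the image $\ell'$ of $\ell$ in the plane $\Phi/\iota$ is a line on which $P$ has degree $\leq 1$.

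In case (a), each fiber of $P$ is irreducible with one place at infinity, and its semigroup of pole orders is generated by $p$ and $q$. The degree of $P$ on $\ell'$ is the pole order of an equation of $\ell'$ on a general fiber, so it is not $1$. It is not $0$, since no fiber is a line.

In case (b), the lines $\ell'$ and $g\ell'$ are equal or disjoint. By B\'ezout's theorem they have the same point at infinity in the weighted projective plane. This point is not a zero of the leading form, so $P$ has degree $\geq 2$ on $\ell'$.
\end{proof}

\subsubsection{Reduction of an embedded disc}
The next lemma is a local form of the divisibility theorem of Abhyankar and Moh, in the spirit of Sathaye \cite{Sa2}.

\begin{lem}\label{cusp}
Let $\Spec\C[[\theta,s]]\to\Spec\C[[\theta,p,q]]$ be a finite morphism over $\C[[\theta]]$ which is a closed immersion outside $\theta=0$. Then the reduced image of $\theta=0$ is smooth.
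\end{lem}
\begin{proof}
Otherwise choose $p,q$ so that their orders $m$ and $m'$ on $\theta=0$ satisfy $m<m'$ and $m\nmid m'$. The image surface has an equation $h\in\C[[\theta,p]][q]$, monic of degree $m$. Its conductor is generated by $h_q/p_s$ and supported on $\theta=0$, so $h_q/p_s=\theta^k\cdot\text{unit}$. For $M$ large, the slice $\theta=p^M$ is therefore a plane branch of multiplicity $m$ and conductor $kmM$.

For infinitely many $M$ these branches have the same sequence $m=d_0>\dots>d_\ell=1$ of characteristic divisors. Let $h_j$ be the approximate root of $h$ of degree $m/d_{j-1}$. Its formation commutes with slicing. By \cite{AM2}, the orders $r_j$ of the $h_j$ on the slice satisfy $d_j=\gcd(m,r_1,\dots,r_j)$ and $r_1=m'$, and the conductor is
$$kmM=\sum_{j=1}^{\ell}\Big(\frac{d_{j-1}}{d_j}-1\Big)r_j-m+1 .$$
As $h_j$ pulls back to a series in $\C[[\theta,s]]$, we have $r_j=k_jmM+o_j$ for $M$ large, with $k_j,o_j\geq 0$ independent of $M$. Comparing constant terms gives
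$$\sum_j\Big(\frac{d_{j-1}}{d_j}-1\Big)o_j=m-1=\sum_j\Big(\frac{d_{j-1}}{d_j}-1\Big)d_j .$$
Each $o_j$ is a multiple of $d_j$ and not of $d_{j-1}$, so $o_j\geq d_j$. But $o_1=m'>d_1$, a contradiction.
\end{proof}

\subsubsection{The position of the plane}

\begin{prop}\label{position}
After the base change $\theta^{|G|}=t$, the functions of $\cO(\Phi)$ are regular along $F_0$ and constant on it. The point of $\Phi$ that they define is fixed by $G$.
\end{prop}
\begin{proof}
Let $k=\C(\!(t)\!)$. The $t$-adic completion of $A$ is $\cO(F_0)[[t]]$. So the affinoid domain $B=\{|x_i|\leq 1\}$ of the generic fiber is a closed unit bidisc over $k$, with reduction $F_0$. Over $\bar k$ we identify the generic fiber with $\Phi$. Choose weighted coordinates $\xi_i$ on $\Phi$ which are eigenvectors of $G$, and put $\varrho=\max|\xi_i|^{1/\deg\xi_i}$. This function is Galois invariant. The domain $\{\varrho\leq\lambda\}$ has reduction $Z_\lambda=\Phi$ for $\lambda=1$, and $Z_\lambda=\C^2/\Gamma$ for $\lambda>1$. Let $\lambda_1=\max(1,\sup_B\varrho)$, and consider the reduction map $F_0\to Z_{\lambda_1}$.

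Assume first that it is constant. If $\lambda_1=1$ we are done. If $\lambda_1>1$, its value is not the vertex. So there are an index $i$ and a fractional monomial $c$ in $t$, with $|c|>1$, such that $|1-\xi_i/c|<1$ on $B$. The norm $h\in R$ of $1-\xi_i/c$ has $\nu_0(h)\geq 1$, and its expansion in $\theta$ begins with $1$. Multiplying $h/t$ by a suitable polynomial in $t$ with constant term $1$, we contradict Lemma \ref{degenerate} (2).

Assume now that it is not constant. Choose a straight line of $F_0$ on which it is not constant, and lift it to a closed disc $\Delta\subset B$ defined over $k$. Let $\lambda=\max(1,\min_\Delta\varrho)$. Over a finite extension of $k$, the set $\Delta\cap\{\varrho\leq\lambda\}$ is a non empty finite disjoint union of closed discs $\Delta_j$. Each of them reduces to a map $\A^1\to Z_\lambda$, which is not constant. Indeed, if $\Delta_j=\Delta$, then $\lambda=\lambda_1$ and this is the choice of $\Delta$. Otherwise some $|\xi_i|$ exceeds its bound just outside $\Delta_j$, so the reduction of $\xi_i$ has positive degree. If $\lambda>1$, these maps avoid the vertex, by minimality of $\lambda$. The union $\mathcal L$ of their images is thus a Galois stable curve in the smooth locus of $Z_\lambda$.

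This curve is smooth. Fix one of its points. The residue class of this point is an open bidisc, and $\Delta$ meets it in finitely many disjoint open discs, each embedded as a closed subset. By Lemma \ref{cusp}, each of them reduces to a smooth branch. The formal surfaces defined by two of them meet along a curve, which lies in the special fiber because the discs are disjoint. So all these branches coincide.

Hence $\mathcal L$ is a disjoint union of lines. For $\lambda=1$ this contradicts Lemma \ref{nolines}. For $\lambda>1$, the preimage of $\mathcal L$ in $\C^2\setminus\{0\}$ is again a disjoint union of lines. By B\'ezout's theorem they share their point at infinity. This point of $\mathbb P^1$ is fixed by $\Gamma$ and by the Galois action, contrary to Proposition \ref{duval}.
\end{proof}

\subsubsection{Functions bounded at infinity}\label{end}
If there is no exceptional value, Theorem \ref{structure} and Proposition \ref{position} give $\cO(\Phi)^G\subset A$. This contradicts Lemma \ref{degenerate} (1).

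Assume that $a=1$ is exceptional, so that $\Phi$ is $\xi^2-\eta^2=1-\zeta^3$, and put $\eps=t-1$. The fixed points of $G$ are $(\pm1,0,0)$. Changing the signs of $\xi$ and $\eta$, we can assume that $F_0$ lies over $(1,0,0)$. For a suitable $i\in\{1,2\}$, the elements
$$x=(\xi-1)/t,\qquad z=\eta/\tau,\qquad y=\zeta/t^{i/3}$$
belong to $R$. They have $\nu_0>-1$, so they are regular along $F_a$ for all $a\neq 1$. Their invariants are
$$\begin{array}{c|ccccc}
 & \eps & x & z & x+z & y\\ \hline
\deg & 0&3&3&3&2\\
\delta & 1&-1&-1/2&-1/2&-i/3\\
\ord \text{ of the leading form} & 2&-2&-2&-1&-1
\end{array}$$
Consider the list
$$1,\quad \eps y,\quad \eps x,\quad \eps z,\quad \eps y^2,\quad \eps^2xy,\quad \eps(x+z)y,\quad \eps(x+z)^2 .$$
Its first seven members form a $K$-basis of the elements of degree $\leq 5$, adapted to the filtration. Each member $b$ satisfies $\delta(b)<1$ and $\ord\bar b\geq 0$. By Theorem \ref{structure}, $\bar b$ belongs to the localization of $\gr A$ at every value $a$, hence to $\gr A$.

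We show by induction on the degree that there is $b'\in A$ with leading form $\bar b$ and $\delta(b'-b)<0$. Any lift of $\bar b$ to $A$ can be written $b+\sum\varphi_jb'_j$, with $\varphi_j\in K$ and $b_j$ of lower degree. Subtracting the polynomial parts of the $\varphi_j$ keeps it in $A$. The remaining terms satisfy $\delta(\varphi_jb_j')\leq\delta(b_j')-1<0$.

The elements $(\eps x)'$ and $(\eps(x+z)^2)'$ of $A$ have $\delta=0$, and their values at infinity are $\xi-1$ and $\eta^2$. The ring $\cO(\Phi)$ is finite over $\C[\xi,\eta^2]$. This contradicts Lemma \ref{degenerate} (1) again. So \eqref{hyp} is impossible, and Theorem \ref{main} is proved. \qed

\end{document}
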